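\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,times,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}
\def\TT{{\mathbb T}}
\def\eps{\varepsilon}
\def\Lg{\mathsf L}
\def\se{{\mathsf s}}
\def\ey{{\mathsf e}}
\def\EE{\mathcal E}
\def\NN{\mathcal N}
\def\bL{\mathbf L}
\def\bc{\mathbf c}
\def\bx{\mathbf x}
\def\tO{\widetilde O}
\def\lin{{\rm lin}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}

\title[Blow-up for the Log-Euler equation]{Finite time blow-up for logarithmically supercritical two-dimensional Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

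\begin{document}

\begin{abstract}
We study the two-dimensional Euler equation on the torus, with a Biot--Savart law made more singular by a slowly growing Fourier multiplier. Solutions are known to be globally regular if the multiplier grows like a double logarithm. We prove that a large power of a single logarithm leads to finite time blow-up, without boundary and without forcing. The initial datum has any prescribed finite number of derivatives if the power is large enough, and it is $C^\infty$ for a class of multipliers that barely outgrow all powers of the logarithm. The datum is explicit: it is a shear flow perturbed by a sequence of very small waves.
\end{abstract}

\subjclass[2020]{35Q35, 35B44, 76B47}
\keywords{Active scalar, Log-Euler equation, supercritical, finite time blow-up, contour dynamics, critical layer.}

\maketitle

\section{Introduction}

The proof of global regularity for the two-dimensional Euler equation has very little room to spare. To find out whether the same is true of the equation itself, Chae, Constantin and Wu \cite{CCW} proposed to study the active scalar
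\begin{equation}\label{eq:main}
\partial_t\theta+u\cdot\nabla\theta=0,\qquad u=\nabla^\perp\Lambda^{-2}P(\Lambda)\theta,
\end{equation}
where $\Lambda=(-\Delta)^{1/2}$, $\nabla^\perp=(-\partial_2,\partial_1)$, and the multiplier $P$ grows slowly at infinity. They proved global regularity when $P(r)$ behaves like $(\ln\ln r)^a$ with $a\le1$. Dabkowski, Kiselev, Silvestre and Vicol \cite{DKSV} and Elgindi \cite{E} extended this, under mild structural assumptions, to all $P$ with
\begin{equation}\label{eq:osgood}
\int_1^\infty\frac{dr}{r\ln(2r)P(r)}=\infty .
\end{equation}
Condition \eqref{eq:osgood} fails for every positive power of $\ln r$. These works leave open whether regular solutions of such \emph{Log-Euler} equations can actually become singular.

Known blow-up results for \eqref{eq:main} use a boundary, discontinuous data, or a force. On the half-plane, and for $P(r)=r^\alpha$ with small $\alpha$, singularities were found for patches by Kiselev, Ryzhik, Yao and Zlato\v s \cite{KRYZ}, and for smooth data by Zlato\v s \cite{Z}. Miao, Tan, Xue and Xue \cite{MTXX} treated half-plane patches for a class of multipliers violating \eqref{eq:osgood}. On the plane, C\'ordoba, Dom\'inguez, Lucas-Manch\'on and Mart\'inez-Zoroa \cite{CDLM} obtained blow-up for $P(r)=r^\alpha$, $1<\alpha<2$, with a force of limited regularity; we refer to their paper for further literature. Unforced blow-up from smooth data was recently established for the three-dimensional Euler equations \cite{OAI,ABC} and for the porous media equation \cite{Zh,Dai}. Those constructions amplify short waves exponentially. As explained in \cite{CDLM}, this amplification is absent when the symbol of the velocity is odd, as it is in \eqref{eq:main}.

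In this paper we prove blow-up for \eqref{eq:main} on $\TT^2$, with no force, for multipliers of logarithmic growth. Section~\ref{sec:linear} analyzes a weakly unstable arrangement of three thin fronts. In Section~\ref{sec:datum} we write down the initial datum and reduce the theorems to an inductive step. Section~\ref{sec:model} constructs an approximate solution for this step, Section~\ref{sec:compare} compares it with the true solution, and Section~\ref{sec:eye} closes the induction.

\subsection{Assumptions on $P$}
We assume that, on functions of mean zero,
\begin{equation}\label{eq:heat}
\Lambda^{-2}P(\Lambda)=\int_0^\infty e^{\tau\Delta}\,p(\tau)\,d\tau,
\end{equation}
where $p\in C^1(0,\infty)$ is bounded at infinity. We also assume that, for some $a>0$ and $\tau_0\in(0,1)$,
\begin{equation}\label{eq:P}
p(\tau)>0,\qquad \frac{a}{\ln(1/\tau)}\le-\frac{\tau p'(\tau)}{p(\tau)}\le\frac1{\sqrt{\ln(1/\tau)}}\qquad\mbox{for }0<\tau\le\tau_0 .
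\end{equation}
The main examples are
\begin{equation}\label{eq:examples}
P(r)=\ln^{a_1}(1+r^2),\qquad P(r)=\exp\Big(\ln^{1+\nu}\big(1+\ln(1+r^2)\big)\Big)-1\quad(\nu>0).
\end{equation}
In both cases $P(r)=\Pi(r^2)$ with $\Pi$ holomorphic off $(-\infty,0]$. Thus \eqref{eq:heat} holds with $p(\tau)=\frac1{2\pi i}\int e^s\,\Pi(s/\tau)\frac{ds}s$, integrated over a Hankel contour. By dominated convergence, $p(\tau)\sim\Pi(1/\tau)$ and $-\tau p'(\tau)\sim\tau^{-1}\Pi'(1/\tau)$ as $\tau\to0$. So the first example satisfies \eqref{eq:P} for every $a<a_1$, and the second for every $a$.

\subsection{Main results}
By the usual energy method, a datum in $H^3(\TT^2)$ gives a unique local $H^3$ solution of \eqref{eq:main}. It can be continued as long as $\int\|\nabla u\|_{L^\infty}dt$ is finite.

\begin{theorem}[\bf Finite time blow-up for the Log-Euler equation]\label{thm:log}
There is an absolute constant $a_0$ with the following property. Let $N\ge3$ be an integer, and let $P$ satisfy \eqref{eq:heat}--\eqref{eq:P} with $a\ge a_0N$. Then there exists $\theta_0\in C^N(\TT^2)$ for which the solution of \eqref{eq:main} has maximal time of existence $t_{\max}\le1$. Moreover,
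\[
\int_0^{t_{\max}}\|\nabla u(t)\|_{L^\infty}dt=\infty,\qquad \limsup_{t\to t_{\max}}\|\theta(t)\|_{C^\alpha}=\infty\quad\mbox{for every }\alpha>0 .
\]
In particular, this holds for $P(r)=\ln^{a_1}(1+r^2)$ with $a_1>a_0N$.
\end{theorem}

\begin{theorem}[\bf Blow-up from smooth data]\label{thm:smooth}
Suppose that \eqref{eq:P} holds for every $a$, with $\tau_0$ depending on $a$. Then the datum in Theorem~\ref{thm:log} can be taken in $C^\infty(\TT^2)$. In particular, this holds for the second multiplier in \eqref{eq:examples}, for every $\nu>0$.
\end{theorem}

\begin{remark}[\bf What remains open]
The constant $a_0$ is very large. We do not treat multipliers between the double logarithm and these large powers, so we do not show that \eqref{eq:osgood} is sharp. For a fixed power of the logarithm our datum has only finite smoothness. The method also does not apply to the dissipative equations of \cite{DKSV}.
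\end{remark}

The datum is a sum of layers, each made of three parallel fronts and a tiny wavy front, the \emph{seed}. Suppose the first $n-1$ layers create a hyperbolic point. This point makes layer $n$ exponentially thin. Since $P$ is unbounded, the layer then evolves much faster than its surroundings, in spite of its small amplitude. The stretching also lowers the wave number of the seed, until it reaches a narrow band in which the three fronts are unstable. The resulting wave opens a row of cat's eyes at the location of layer $n+1$, and their hyperbolic points start the next stage. It is essential that the instability is weak: the new hyperbolic points complete their work while the wave is still linear. We control each stage only in a small window.

Several ingredients come from earlier work. Cascades of layers, each amplified by its predecessors, go back to C\'ordoba and Mart\'inez-Zoroa \cite{CM}. Exponentially small seeds placed in the initial datum are used in \cite{OAI,Zh,Dai}. For the surface quasi-geostrophic equation, critical layers of edge waves are discussed in \cite{HPGS}, and a cascade of filament instabilities was observed numerically by Scott and Dritschel \cite{SD}. Instability through the resonance of waves with energies of opposite sign is classical \cite{Ca}. Our analytic norms are in the spirit of Duchon and Robert \cite{DR}.

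\section{A weakly unstable system of three fronts}\label{sec:linear}

\subsection{Parameters}
Fix a large absolute constant $B$, then a much larger absolute constant $A$, and let $a_0=50A^2B$. Take $S_{-1}$ large, depending on these and on $p$, and set $S_{n+1}=S_n^A$. The parameters of stage $n\ge1$ are
\begin{equation}\label{eq:param}
\begin{gathered}
S=S_n,\quad T=S_{n-1},\quad T_-=S_{n-2},\quad \sigma=S^{-A},\quad \Lg=|\ln\sigma|,\quad \eps=\Lg^{-10},\\
\delta=\sigma^{3B},\quad h=\delta^4,\quad M=\sigma^{-4},\quad G=S^{100}\sigma^{-2},\quad \Sigma=G\sigma .
\end{gathered}
\end{equation}
We add the index $n$ only when needed. A subscript $+$ refers to stage $n+1$, so that $T_+=S$ and $S_+=1/\sigma$.

We write $X\lesssim Y$ or $X=\tO(Y)$ if $|X|\le S^CY$. Constants $C$ in exponents are absolute, and do not depend on $A$ or $B$. Thus $X\lesssim\sigma^{1/2}$ implies $X\le\sigma^{1/3}$, for instance. Any fixed power of $\Lg$ is much smaller than any fixed power of $T_-$.

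The geometry of a stage depends on one number $|\xi|\in[1,e^{T+1}]$, which will be the length of a stretched vector. We put
\begin{equation}\label{eq:w}
w=\frac{\delta^3}{|\xi|},\qquad w_*=\delta^3e^{-T},\qquad R=\frac1{|\xi|}+e^{-T_-},\qquad \ell=\frac{\delta^2R}{w},\qquad \mu=\frac G{p(w_*^2)} .
\end{equation}
Here $w$ is the width of the layer, $\mu$ is its amplitude, and $\delta^{-1}\le\ell\le e^{2T}$. By \eqref{eq:P},
\begin{equation}\label{eq:passive}
\mu\,p(\varrho^2)\le G(2T_-/T)^a\le G\sigma^{a/(2A^2)}\le\delta^{20}\qquad\mbox{for }\delta^2e^{-T_-}\le\varrho\le\tau_0^{1/2}.
\end{equation}
Applying this at stage $n+1$ with $\varrho=w_*$ gives $\mu_+\le\delta_+^{20}\mu$.

\subsection{The kernel}
In units of $w$, the part $\tau\le(w\ell)^2$ of \eqref{eq:heat} is described by the kernel
\[
K(X)=\int_0^{\ell^2}\frac{e^{-|X|^2/4\tau}}{4\pi\tau}\,\frac{p(w^2\tau)}{p(w_*^2)}\,d\tau=K^\sharp(X)+K^\flat(X),
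\]
where $K^\sharp$ is the contribution of $\tau\le h$. The quotient in the integrand is positive and at most $C(1+\tau^{-\iota})$, where $\iota=T^{-1/2}$. Note that $h^{-\iota}\le2$. Hence, for real $X$ and complex $X'$ with $|X'-X|\le|X|/10$,
\begin{equation}\label{eq:K}
|\nabla K(X')|\le C|X|^{-1}\big(1+|X|^{-2\iota}\big)e^{-|X|^2/(C\ell^2)} .
\end{equation}
The same holds for $K^\flat$ with $|X|$ replaced throughout by $|X|+\sqrt h$. Let
\[
E_k(z)=\int_\RR K^\flat(x,z)e^{-ikx}dx=\int_h^{\ell^2}\frac{e^{-\tau k^2-z^2/4\tau}}{\sqrt{4\pi\tau}}\,\frac{p(w^2\tau)}{p(w_*^2)}\,d\tau .
\]
The function $kE_k(z)$, and its derivatives with respect to $\ln|k|$ and $\ln|\xi|$, are bounded by
\begin{equation}\label{eq:Ebound}
C\min\big\{1,\ell|k|,(h|k|)^{-1}\big\}\,e^{-0.9|kz|}.
\end{equation}

If $|\ln|\xi|-T|\le\Lg^2$, the quotient equals $1+O(T^{-2/5})$ for $h\le\tau\le1/h$, and we recover the Euler kernel:
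\begin{equation}\label{eq:Euler}
E_k(z)=\big(1+O(T^{-1/3})\big)\frac{e^{-k|z|}}{2k},\qquad E_0(z)-E_0(0)=-\frac{|z|}2+O(T^{-1/3}),
\end{equation}
for $T^{-1}\le k\le T$ and $|z|\le4$. These relations may be differentiated once with respect to $k$ or $\ln|\xi|$, and also with respect to $z$ when $|z|\ge1/T$.

\subsection{The three fronts}
We place fronts at the heights $z_l=l$, $l=-1,0,1$, with strengths
\[
q_{-1}=1,\qquad q_0=-b,\qquad q_1=1-2b,
\]
where $b\in[\frac1{4\Lg},\frac1{2\Lg}]$ is chosen below. They generate the shear flow $U(z)=\sum_lq_lE_0(z-l)$. By \eqref{eq:Euler}, up to errors $O(T^{-1/3})$,
\[
U(-1)-U(0)=\tfrac32b,\qquad U(1)-U(0)=-\tfrac12b,\qquad U'=1-\tfrac32b\ \mbox{ on }[-2,-1-1/T].
\]
Small waves on these fronts, seen from a height $z_\se$, are governed by the matrix
\[
\bL_k=\diag\big(U(l)-U(z_\se)\big)-\Big(|q_lq_m|^{1/2}\sgn(q_m)E_k(l-m)\Big)_{l,m=-1,0,1}.
\]
The fronts $-1$ and $0$ have detuning $d$ and coupling $\beta$ given by
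\[
\begin{aligned}
d&=(\bL_k)_{-1,-1}-(\bL_k)_{00}=U(-1)-U(0)-(1+b)E_k(0),\\
\beta&=(\bL_k)_{-1,0}=-(\bL_k)_{0,-1}=\sqrt b\,E_k(1).
\end{aligned}
\]
For $k\ge1$ the entry $(\bL_k)_{11}$ lies below the other two diagonal entries by at least $b/3$.

We make the following choices at $|\xi|=e^T$. The increasing function $d$ of $k$ has a unique positive zero $k_c=(1+o(1))/(3b)$. By continuity, we fix $b$ so that the value $\beta_c$ of $\beta$ at $k_c$ satisfies
\[
k_c\beta_c=\sigma .
\]
Then $k_c=(1+o(1))\Lg$. The heights $z_\se$ of the seed and $z_\ey$ of the cat's eyes are defined by
\begin{equation}\label{eq:heights}
\begin{aligned}
U(z_\se)&=U(-1)-E_{2k_c}(0), & z_\se&=-1-(\tfrac34+o(1))b,\\
U(z_\ey)&=U(-1)-E_{k_c}(0), & z_\ey&=-1-(\tfrac32+o(1))b .
\end{aligned}
\end{equation}

For general $|\xi|$, the wave number of the seed is $\kappa=k_ce^{2T}/|\xi|^2$. Let $-d_1$ be the derivative of $d|_{k=\kappa}$ with respect to $\ln|\xi|$ at $|\xi|=e^T$, so that $d_1=(1+o(1))/k_c$. For $n\ge2$ we set
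\begin{equation}\label{eq:Gamma}
\gamma_*=\tfrac12\Sigma_{n-1}T\in[S,S^2],\qquad \Gamma=\frac{\pi k_cG\beta_c^2}{2\gamma_*d_1}\in[S^{97},S^{100}],\qquad q_\se=e^{-S^5},\qquad h_\se=e^{-S}.
\end{equation}

\subsection{Passage through the resonance}
Now let $|\xi|$ depend on $t\in[0,1]$, and put $\gamma=\frac d{dt}\ln|\xi|$. Let $t_1$ be the time at which $\kappa=\sigma^{-5}$. Assume that $|\gamma/\gamma_*-1|\le\eps$ from then on, and let $\lambda(t)$ be real with $|\lambda|\le2S^3$. For a wave number $k(t)$ proportional to $\kappa(t)$, consider
\begin{equation}\label{eq:ODE}
i\dot Y=k\big(G\bL_k+\lambda\diag(l-z_\se)\big)Y+F,\qquad Y\in\mathbb C^3,
\end{equation}
from $t_1$ until $d|_{k=\kappa}=-\beta_c$.

\begin{lemma}[\bf Growth of the seed]\label{lem:ODE}
There is a non-decreasing function $\rho$ with $\rho(t_1)=q_\se e^{-\Gamma}$ such that the following hold.
\begin{itemize}
\item[(a)] For $k=j\kappa$, $j\in\mathbb Z\setminus\{0\}$, the propagator of \eqref{eq:ODE} from $t'$ to $t\ge t'$ has norm $\lesssim\rho(t)/\rho(t')$.
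\item[(b)] Let $k=\kappa$, $Y(t_1)=0$ and $F_l=-\kappa G|q_l|^{1/2}E_\kappa(l-z_\se)\rho(t_1)$. There is a first time $t_2$ at which $|Y_{-1}|=\sigma^B$. At this time $|d|\le C\eps\beta_c$ and $\rho\le\sigma^B$.
\item[(c)] Continue this solution with $F=0$ until the time $t_3$ at which $|Y_{-1}|=S^3\sigma^2$. Then $t_3-t_2\le B\Lg/\Sigma$. On $[t_2,t_3]$ we have $|Y|\le C|Y_{-1}|$ and
\[
Y_{-1}(t)=Y_{-1}(t_2)\,e^{(\widetilde\Sigma-i\Omega)(t-t_2)}\big(1+O(S^{-80})\big),
\]
with constants $\widetilde\Sigma=\Sigma(1+O(\eps^2))$ and $\Omega=\kappa G\,(U(z_\ey)-U(z_\se))|_{t=t_2}+O(\eps\Sigma)$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:ODE}]
By conjugation we may assume $k>0$.

\emph{Away from the resonance.} For $k\ge3k_c$, the non-self-adjoint part of $kG\bL_k$ has norm at most $CGe^{-2.7k_c}\le1$, by \eqref{eq:Ebound}. Now let $k\le3k_c$ and $d\ge C_1\beta_c$, with $C_1$ a large constant. Then $\bL_k$ has three distinct real eigenvalues, and its matrix of eigenvectors is $I+O(\beta_c/d+\sigma^{1/2})$. Since $d$ is monotone in time, this matrix has total variation $O(1/C_1)$. In the eigenbasis, the term containing $\lambda$ is real diagonal up to an error whose time integral is $o(1)$. So the propagator is bounded, and it is diagonal and unitary up to $O(1/C_1)$. This proves (a), except for $j=1$ in the window $-\beta_c\le d\le C_1\beta_c$.

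\emph{The window.} It lasts for a time $\lesssim\sigma$. A constant change of basis $I+\tO(\sigma)$ decouples $Y_1$, up to errors $\tO(\sigma^2)$ in $\bL_k$. We drop these errors and the term with $\lambda$, and replace $\beta$ by $\beta_c$. Since $G\sigma^2\lesssim1$, the discarded part of the generator has time integral $\lesssim\sigma$. By Duhamel's formula it will not affect the bounds below.

Remove from $(Y_{-1},Y_0)$ the phase generated by the mean of their diagonal entries, and set $\alpha_1=Y_{-1}+Y_0$, $\alpha_2=i(Y_{-1}-Y_0)$. In the time $\int\kappa G\,dt$ we obtain the real system
\begin{equation}\label{eq:two}
\alpha_1'=(\beta_c-d/2)\alpha_2,\qquad \alpha_2'=(\beta_c+d/2)\alpha_1,
\end{equation}
on an interval of length $\lesssim1/\beta_c$. Its propagator has determinant one.

While $d\ge2\beta_c$, the quantity $(d/2+\beta_c)\alpha_1^2+(d/2-\beta_c)\alpha_2^2$ is non-increasing. This bounds $\alpha_1$, and then $\alpha_2$ by integration. So the propagator and its inverse are $\lesssim1$.

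Once $d\le2\beta_c$, the propagator has non-negative entries. Take the solution that equals $(1,1)$ when $d=2\beta_c$. The derivatives of $\alpha_1/\alpha_2$ and $\alpha_2/\alpha_1$ are at most $2\beta_c$, so both ratios are $\lesssim1$. Define $\rho=\rho(t_1)\sqrt{\alpha_1\alpha_2}$, and $\rho=\rho(t_1)$ at earlier times. Comparison with this positive solution gives (a).

From \eqref{eq:two} we get $\rho'/\rho\ge(\beta_c^2-d^2/4)^{1/2}$. For an upper bound, differentiate $\nu\alpha_1^2+\alpha_2^2/\nu$ with the monotone weight $\nu^2=(\beta_c+d/2)/(\beta_c-d/2+\eps^2\beta_c)$. Since $\dot d=-\gamma_*d_1(1+O(\eps))$, the two bounds give
\begin{equation}\label{eq:gain}
\ln\frac{\rho(t)}{\rho(t_1)}=\frac{k_cG}{\gamma_*d_1}\int_{d(t)}^{2\beta_c}\big(\beta_c^2-s^2/4\big)^{1/2}ds+O(\eps\Gamma).
\end{equation}
The main term equals $\Gamma$ exactly when $d(t)=0$.

\emph{The forcing.} Let $k=\kappa$. If $|k-2k_c|\ge k_c/2$, then $\|\bL_k^{-1}\|\lesssim1$ by \eqref{eq:heights}. Adding $(kG\bL_k)^{-1}F=\tO(\rho(t_1))$ to $Y$ then leaves a forcing whose time integral is $\tO(\rho(t_1))$.

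If $|k-2k_c|\le k_c/2$, the eigenbasis is $I+\tO(\sigma)$, with total variation $\tO(\sigma)$. Two eigenvalues stay $\gtrsim1$ in modulus, and we integrate by parts in their components. The eigenvalue of the front $-1$ crosses zero once, at $k=(2+o(1))k_c$. Its component is given by an oscillatory integral. The amplitude is comparable to $G\rho(t_1)$. The phase has a monotone derivative, and near the stationary point its second derivative is comparable to $G\gamma_*$ and constant up to a factor $1+o(1)$. The factor produced by $\lambda$ varies at a rate $\lesssim1$. Stationary phase therefore gives a contribution comparable to $(G/\gamma_*)^{1/2}\rho(t_1)$.

At the start of the window we thus have $|Y_0|+|Y_1|\le|Y_{-1}|/2$, and $|Y_{-1}|$ equals $\rho(t_1)/\sigma$ up to a factor $S^{\pm C}$. Since $\operatorname{Im}(\bar\alpha_1\alpha_2)=|Y_{-1}|^2-|Y_0|^2$, the real and imaginary parts of $(\alpha_1,\alpha_2)$ form a well-conditioned basis of $\RR^2$. So the solution grows like the norm of the propagator, and $|Y_{-1}|$ equals $\rho/\sigma$ up to a factor $S^{\pm C}$ in the whole window. As $|\ln q_\se|\le\eps\Gamma$, (b) follows from \eqref{eq:gain}.

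\emph{The final interval.} On $|t-t_2|\le S/\Sigma$, the generator differs from $kG\bL_k|_{t=t_2}$ by a matrix whose time integral is at most $GS^6/\Sigma^2=S^{-94}$. The frozen system has a well-conditioned eigenbasis. Its exponents are $\pm\widetilde\Sigma-i\Omega$ and one imaginary number. The formulas for $\widetilde\Sigma$ and $\Omega$ follow from $|d|\le C\eps\beta_c$ and \eqref{eq:heights}. During the first half of this interval $|Y|$ grows by a factor at least $e^{S/2}$. Hence $Y(t_2)$ is parallel to the growing eigenvector up to $O(S^{-90})$, and (c) follows.
\end{proof}

We also need bounds in physical space. Write $D=\partial_t+2\gamma x\partial_x$, so that $D(\kappa x)=0$.

\begin{lemma}[\bf Propagators on $L^\infty$]\label{lem:mult}
\begin{itemize}
\item[(a)] Let $Q$ be real with $|Q|\le3$, and let $|\xi(t)|\in[1,e^{T+1}]$ be arbitrary. The propagator of $Dg=GQ\,\partial_xK^\flat(\cdot,0)*g$ has norm $\lesssim\sigma^{-1}$ on $L^\infty(\RR)$.
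\item[(b)] On $[t_2,t_3]$, let every Fourier mode evolve by \eqref{eq:ODE} with $F=0$. The resulting propagator has norm $\lesssim\sigma^{-1/2}e^{\Sigma(t-t')}$ on $L^\infty(\RR;\mathbb C^3)$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:mult}]
Suppose that $|m|\le1$, that $m(+\infty)=m(-\infty)$, and that
\[
|km'(k)|\le J\min\{1,e^{CT}|k|,e^{CT}/|k|\}
\]
with $1\le J\le e^T$. Applying $\|\check m\|_{L^1}^2\le C\|m\|_{L^2}\|m'\|_{L^2}$ to dyadic pieces shows that $m$ is a multiplier on $L^\infty$ of norm at most $CT\sqrt J$. By \eqref{eq:Ebound}, this gives (a), with $J=CG$.

In (b), for $|k|\ge T/2$ the off-diagonal entries are exponentially small in $k$. After a translation of each component, the same argument applies with $J\lesssim\sigma^{-1}$. For $0<k\le T$ it suffices to bound the propagator of $kG\bL_k|_{t=t_2}$ by $\Lg^Ce^{\Sigma(t-t')}$. Indeed, freezing the generator again costs at most $S^{-90}$ after integration in time, and Duhamel's formula bounds the derivative in $\ln k$ with an extra factor $J\lesssim\sigma^{-1}$.

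If $k\ge0.9k_c$, we decouple $Y_1$ up to errors $\tO(\sigma^{1.7})$ in $\bL_k$. These are negligible, since $kG(t_3-t_2)\lesssim\sigma^{-1}$. If $|d|\ge3\beta$, the remaining $2\times2$ block has real eigenvalues and a well-conditioned eigenbasis. Otherwise $k\beta=\sigma(1+O(\sigma^{1/2}))$, and the energy estimate gives the bound.

If $k\le0.9k_c$, put $y_l=\sgn(q_l)|q_l|^{1/2}Y_l$. The frozen system conserves
\[
\mathcal Q(Y)=\sum_{l,m}E_k(l-m)y_l\bar y_m-\sum_l\sgn(q_l)\big(U(l)-U(0)\big)|Y_l|^2 .
\]
The matrix $(E_k(l-m))$ decreases with $k$ as a quadratic form, so by \eqref{eq:Euler} it is at least $1.6\,b\,I$. Hence $b^2|Y|^2\le\mathcal Q(Y)\le C(|Y|+|\bL_kY|)|Y|$. This is enough if $E_k(0)$ is bounded. If $E_k(0)$ is large, then $\bL_k$ is, up to $O(1)$, equal to $-E_k(0)$ times a bounded rank one matrix of trace $2-3b$. So it has one large real eigenvalue with bounded spectral projection. On the complementary invariant plane $\bL_k=O(1)$, and we use $\mathcal Q$ there.
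\end{proof}

\section{The initial datum and the induction}\label{sec:datum}

\subsection{The datum}
Let $\Theta$ be smooth and non-decreasing, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. Let $\chi_0\in C_c^\infty(-\pi,\pi)$ equal $1$ on $[-1,1]$. In every stage the initial value of $|\xi|$ is $e^{T_1}$, which determines $w_n(0)$ and $\kappa_n(0)$. We multiply $\kappa_n$ by a constant $1+O(e^{-T_n})$ so that $\kappa_n(0)/w_n(0)$ is an integer; this affects none of the estimates. Define heights by
\[
y_1=0,\qquad y_{n+1}=y_n+w_n(0)\,z_{\ey,n}.
\]
For $n\ge2$, with $x=x_1/w_n(0)$, $z=(x_2-y_n)/w_n(0)$ and the parameters of stage $n$, we set
\begin{equation}\label{eq:layer}
\theta_0^n=-\mu\,\chi_0(x_2)\bigg[\sum_{l=-1}^1q_l\,\Theta\Big(\frac{z-l}h\Big)+q_\se\,\Theta\Big(\frac{z-z_\se-2e^{-\Gamma}\cos\kappa(0)x}{h_\se}\Big)\bigg].
\end{equation}

The first layer is not stretched, and we start it with its wave already present. We put $q_\se=0$, and replace $z-l$ in \eqref{eq:layer} by $z-l-2|q_l|^{-1/2}\operatorname{Re}(Y_le^{i\kappa x})$. Here $Y$ is the growing eigenvector of $\bL_\kappa$ with $|Y_{-1}|=\sigma^B$. In this stage $\gamma=\lambda=0$ and $t_2=0$, and Lemmas~\ref{lem:ODE}(c) and~\ref{lem:mult} hold with constant coefficients.

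The initial datum is $\theta_0=\sum_{n\ge1}\theta_0^n$. For $n\ge2$,
\[
\|\theta_0^n\|_{C^N}\le C_Ne^{NT_1}\mu_n\big(\delta_n^{-7N}+e^{CNS_n-S_n^5}\big).
\]
By \eqref{eq:passive} we have $\mu_n\le C\sigma_n^{a/(2A^2)-3}$, while $\delta_n^{-7N}=\sigma_n^{-21BN}$. So the series converges in $C^N$ if $a\ge a_0N$. Under the assumption of Theorem~\ref{thm:smooth}, $\mu_n$ decays faster than every power of $\sigma_n$, and $\theta_0\in C^\infty$.

Let $\mathcal S_1=\{|x_2|\le1\}$ and $\mathcal S_{n+1}=\{|x_2-y_{n+1}|\le b_nw_n(0)/2\}$. These strips are nested, and the layers of index less than $n$ are constant on $\mathcal S_n$.

\subsection{The inductive statement}
From now on we assume, for contradiction, that the solution remains in $H^3$ on $[0,1]$. Let $\theta^n$ be $\theta_0^n$ transported by $u$, and let $v=v_n$ be the velocity generated by $\theta^1+\dots+\theta^{n-1}$. Given a trajectory $\bc(t)$ of $u$ that starts on the line $x_2=y_n$, we define
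\[
\dot\xi=\nabla v(\bc,t)\,\xi,\qquad \xi(0)=e^{T_1}(1,0),\qquad \gamma=\tfrac d{dt}\ln|\xi|,\qquad\gamma_-=\max\{-\gamma,0\}.
\]
We lift all functions to $\RR^2$ and introduce moving coordinates $X$ by
\[
\bx=\bc+w\,(X_1\xi+X_2\xi^\perp)/|\xi| .
\]

\begin{definition}[\bf Prepared stage]\label{def:prep}
Stage $n$ is prepared if there are such a trajectory and a time $t_*\le1/2$ for which the following hold on $[0,t_*]$.
\begin{itemize}
\item[(i)] Every particle in the ball $B(\bc,\sigma R)$ started in $\mathcal S_n$. The field $v$ extends holomorphically to the complex ball of the same center and radius, and $|\nabla v|\le S^3$ there.
\item[(ii)] We have $\int\gamma_-dt\le1-1/S$. If $n=1$, then $t_*=1/2$. If $n\ge2$, then $t_*$ is the first time at which $|\xi|=e^{T+1}$, and $|\gamma/\gamma_*-1|\le\eps$ whenever $|\xi|\ge e^{T-\sqrt T}$.
\item[(iii)] Every particle in $\{|X|\le M\ell\}$ that started in the strip $|x_2-y_n|\le2w(0)$ has $|X_2|<\ell$.
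\end{itemize}
\end{definition}

\begin{proposition}[\bf Inductive step]\label{prop:step}
If stage $n$ is prepared, then so is stage $n+1$.
\end{proposition}

We split every velocity field into a near and a far part, by cutting \eqref{eq:heat} at $\tau=\varrho^2$ with $\varrho=w\ell$. For a scalar bounded by $1$, the near part is at most $C\varrho\,p(\varrho^2)$. The far part is entire, and its gradient is at most $Cp(\varrho^2)|\ln\varrho|$ on $|\operatorname{Im}\bx|\le\varrho$. By \eqref{eq:passive}, the velocity $u_{\ge n}$ generated by the layers of index at least $n$ therefore satisfies
\begin{equation}\label{eq:weak}
|u_{\ge n}^{\rm near}|\le\delta^{10}w\ell,\qquad |\nabla u_{\ge n}^{\rm far}|\le\delta^{10}.
\end{equation}

\begin{proof}[Proof of Theorems~\ref{thm:log} and~\ref{thm:smooth}]
Stage $1$ is prepared, by \eqref{eq:weak} and since $v_1=0$. By Proposition~\ref{prop:step}, every stage is prepared. Then (ii) and \eqref{eq:Gamma} give $\sup_{t\le1}\|\nabla v_n\|_{L^\infty}\ge S_n/2$ for $n\ge2$. On the other hand, $u$ is Lipschitz on $[0,1]$, so the sums $\theta^1+\dots+\theta^{n-1}$ are Lipschitz uniformly in $n$. By \eqref{eq:heat}--\eqref{eq:P}, any H\"older norm of a scalar controls the gradient of its velocity. Hence $\nabla v_n$ is uniformly bounded, a contradiction. Thus $t_{\max}\le1$. The other assertions follow from the continuation criterion and the same H\"older bound.
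\end{proof}

The rest of the paper proves Proposition~\ref{prop:step}. We fix a prepared stage and work in the coordinates $X$. Put $\vartheta=\mu^{-1}\sum_{m\ge n}\theta^m$.

\begin{lemma}[\bf The external field]\label{lem:V}
On $|X|\le M\ell$, particles move with velocity
\begin{equation}\label{eq:frame}
(2\gamma X_1+\lambda X_2,0)+G\nabla^\perp K*\vartheta+V+O(e^{-2M}).
\end{equation}
Here $|\lambda(t)|\le2S^3$. The field $V$ is divergence free and holomorphic on $|\operatorname{Im}X|\le\ell$, and $|V|\le\delta^{7/4}\ell$ there.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:V}]
In the rotating frame, $\nabla v(\bc)$ becomes upper triangular with diagonal $(\gamma,-\gamma)$. The dilation by $w$ adds $\gamma I$. This gives the first term. The second term is $u^{\rm near}_{\ge n}$. The near part of $v$ is $O(e^{-3M})$ by (i), because $\sigma R=\sigma\delta^{-2}w\ell$.

What remains is an entire divergence free field $\nabla^\perp\Phi$, with $\Phi(0)=0$. By (i), Taylor's formula and \eqref{eq:weak}, it is at most $\sigma^{-10}\delta^2\ell$ for $|X|\le4M\ell$, $|\operatorname{Im}X|\le\ell$. On the whole strip it is at most $e^T(\ell+|X|)$. Let $\chi$ be the indicator of $\{|X|\le2M\ell\}$ convolved with a Gaussian of width $\ell$. Then $V=\nabla^\perp(\chi\Phi)$ has the stated properties.
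\end{proof}

\section{An approximate solution made of analytic curves}\label{sec:model}

If we omit the waves, and omit the seeds of the later layers altogether, then initially $\vartheta=-\int_{-\infty}^{X_2}q(z)dz$ near the origin. The density $q$ is supported in five intervals $I_l$ centered at $z_l$, $l\in\{-1,0,1,\se,\ey\}$. The three \emph{main} intervals have half-length $h$ and carry the masses $q_l$. The interval $I_\se$ has half-length $h_\se$ and mass $q_\se$. The interval $I_\ey$ has half-length $h$ and contains all later layers, and $|q|\le\delta$ on it.

We look for level curves of the form $Z(x,z,t)=(x+\zeta(x,t),\,z+\eta(x,z,t))$. They define the scalar $\bar\vartheta=-\int q(z)\mathbf 1_{\{\text{above }Z(\cdot,z)\}}dz$ and the field
\begin{equation}\label{eq:ubar}
\bar u(X)=G\nabla^\perp K*\bar\vartheta+V=G\iint K(X-Z')\,\partial_xZ'\,q'\,dx'dz'+V(X).
\end{equation}
In such integrals a prime denotes evaluation at $(x',z')$. For any function $\mathsf b(x,t)$, the curves are transported by $(2\gamma X_1+\lambda X_2,0)+\bar u$ provided that
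\begin{equation}\label{eq:curves}
D\zeta=2\gamma\zeta+\mathsf b,\qquad D\eta=\bar u_2\circ Z-W\eta_x,\qquad W=\frac{\bar u_1\circ Z+\lambda(z+\eta)-\mathsf b}{1+\zeta_x}.
\end{equation}
The label $x$ of a particle then obeys $\dot x=2\gamma x+W$.

\subsection{Norms}
We use expansions $g=\sum_{j\in\mathbb Z}g_j(x,z,t)e^{ij\phi}$, evaluated at $\phi=\kappa x$. A constant shift of $\phi$ plays no role. Thus $\partial_x=\partial_{\rm s}+\kappa\partial_\phi$, where $\partial_{\rm s}$ differentiates only the coefficients $g_j$. Let $r(t)=\sigma^{-B}\exp(-t-2\int_0^t\gamma_-)$ and
\[
\|g\|=\sum_{j\in\mathbb Z}\sum_{\nu\ge0}\sup_t\,e^{(1-t)|j|}\frac{r(t)^\nu}{\nu!}\|\partial_{\rm s}^\nu g_j(t)\|_{L^\infty},\qquad \|g\|_1=\|g\|+\|\partial_\phi g\|+\sigma^{-B}\|\partial_{\rm s}g\| .
\]
The norm $\|\cdot\|$ is submultiplicative and invariant under translations in $x$. Along the flow of $D$, the weight of the term $(j,\nu)$ decays at a rate at least $|j|+\nu$. Therefore
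\begin{equation}\label{eq:CK}
Dg=F,\quad g|_{t=0}=0\qquad\Longrightarrow\qquad\|g\|_1\le C\|F\| .
\end{equation}
The same holds if $D$ is replaced by a linear evolution that acts separately on each $g_j$ and commutes with translations. The constant is then multiplied by the $L^\infty$ norm of the propagator.

Suppose $\|\nabla Z-I\|\le C\sigma^{1/3}$. Then $Z-Z'$ differs from $(x-x',z-z')$ by a quantity whose norm is a small multiple of $|(x-x',z-z')|$. So we may expand $\nabla K(Z-Z')$ in a Taylor series and estimate it term by term using \eqref{eq:K}. The right side of \eqref{eq:K}, integrated against $|q'|dx'dz'$, is $\lesssim1$, because $\ell\le e^{2T}$ and $h^{-\iota}\le2$. All integrals in this section are estimated in this way. Since $r\ll\ell$, we also have $\|\nabla V\circ Z\|\le C\delta^{7/4}$. In particular, \eqref{eq:ubar} gives
\begin{equation}\label{eq:grad}
\|\nabla\bar u\circ Z\|\lesssim G,\qquad \|\partial_1\bar u_1\circ Z\|=\|\partial_2\bar u_2\circ Z\|\lesssim G\|\eta_x\|+\delta^{7/4}.
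\end{equation}
By the chain rule, and in the same norm,
\begin{equation}\label{eq:dz}
\partial_z(\bar u_2\circ Z-W\eta_x)=-W\partial_x\eta_z+\tO\big(G\|\eta_x\|+\delta^{7/4}\big).
\end{equation}

\subsection{The solution without waves}
We first ignore the seed wave. We let the parametrization follow the particles on the curve $z=z_\se$, which will absorb the large distortion of the phase of the seed.

\begin{lemma}[\bf Slowly varying curves]\label{lem:slow}
On $[0,t_*]$, for $|z|\le2$, there is a solution $Z^0=(x+\zeta,z+\eta^0)$ of \eqref{eq:curves} with $\mathsf b=(\bar u_1\circ Z+\lambda(z+\eta))|_{z=z_\se}$ and with $\zeta=\eta^0=0$ initially. It contains only the harmonic $j=0$, and
\[
\|\eta^0_x\|_1\le\delta^{3/2},\qquad\|\eta_z^0\|_1+\|\zeta_x\|_1\le\delta,\qquad|\eta^0|\le\delta\ell .
\]
Moreover $W^0=G(U(z)-U(z_\se))+\lambda(z-z_\se)+\tO(G\delta)$, and $W^0=\tO(Gh_\se)$ on $I_\se$.
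\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:slow}]
Let $\mathcal H\eta=G\,\partial_xK^\flat(\cdot,0)*\int q\eta\,dz$. Given $(\zeta,\eta)$ satisfying the stated bounds, define new functions with zero initial data by
\[
D\tilde\zeta=2\gamma\tilde\zeta+\mathsf b,\qquad (D-\mathcal H)\tilde\eta=\bar u_2\circ Z-W\eta_x-\mathcal H\eta .
\]
The $x$-derivative of the last right side is
\begin{multline*}
G\iint\big[\partial_xZ\cdot\nabla K(Z-Z')-\partial_1K(x-x',z-z')\big]\eta_x'q'\\
+G\iint\big[K(x-x',z-z')-K^\flat(x-x',0)\big]\eta_{xx}'q'-\partial_x(W\eta_x)+\partial_x(V_2\circ Z).
\end{multline*}
The second kernel has bounded $L^1$ norm in $x'$. Also
\begin{equation}\label{eq:Wint}
(1+\zeta_x)W=\int_{z_\se}^z(\partial_2\bar u_1\circ Z+\lambda)(1+\eta_z)\,dz .
\end{equation}
Together with \eqref{eq:grad}, this gives $\|W\|\lesssim G$ and $\|W_x\|\lesssim G\delta$. So the expression above has norm $\lesssim G(\delta+\sigma^B)\delta^{3/2}+\delta^{7/4}$. By Lemma~\ref{lem:mult}(a) and \eqref{eq:CK}, $\|\tilde\eta_x\|_1\le\delta^{3/2}$.

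Next, $D\tilde\zeta_x=\mathsf b_x$, and $\mathcal H\eta$ does not depend on $z$. Hence \eqref{eq:grad} and \eqref{eq:dz} give $\|\tilde\eta_z\|_1+\|\tilde\zeta_x\|_1\lesssim G(\delta^{3/2}+\sigma^B\delta)$. The undifferentiated equations give $|\tilde\eta|\le\sigma^{-C}\delta^{3/2}\ell$, where we use $\ell(t')\le C\ell(t)$ for $t'\le t$. They also bound $\tilde\zeta$ and, locally, the time derivatives.

Thus the map sends a convex set into a compact subset of itself, for the topology of locally uniform convergence. It is continuous by dominated convergence, and Schauder's theorem gives a fixed point. The statements on $W^0$ follow from \eqref{eq:Wint}.
\end{proof}

From now on $\zeta$ and $\mathsf b$ are fixed. We seek $\eta=\eta^0+f$, with $f$ defined only on the five intervals. Write $\|f\|_{I_l}$ for the norm restricted to $I_l$, and put
\[
[f]_l=\|f\|_{I_l}+\sum_m\|q\|_{L^1(I_m)}\|f\|_{I_m},\qquad W_l=G(U(z_l)-U(z_\se))+\lambda(z_l-z_\se).
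\]

\begin{lemma}[\bf Equation for the perturbation]\label{lem:N}
Let $\|f\|$, $\|f_x\|$ and $\|f_z\|$ be at most $\sigma^{1/3}$. On $I_l$, the equation for $\eta$ reads
\begin{equation}\label{eq:f}
Df+W_lf_x-G\sum_m\partial_xK^\flat(\cdot,z_l-z_m)*\int_{I_m}qf\,dz=\NN(f).
\end{equation}
With $\delta_\se=h_\se$, and $\delta_l=\delta$ for $l\ne\se$, we have
\begin{align}
\|\NN(f)\|_{I_l}&\lesssim G\big(\delta+\|f\|+\|f_x\|\big)[f]_l+G\delta_l\|f_x\|_{I_l}+Gh_\se[f_x]_l,\label{eq:N}\\
\partial_z\NN(f)&=\tO\big(G\delta_l+G[f]_l\big)\,\partial_xf_z+\tO\big(G\delta+G\|f_x\|\big).\label{eq:Nz}
\end{align}
In \eqref{eq:N}, a weight depending on time may be attached to $\NN$ and to the last factor of each term.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:N}]
Let $Z=Z^0+\alpha(0,f)$, $0\le\alpha\le1$. An integration by parts in $x'$ gives
\begin{equation}\label{eq:var}
\frac d{d\alpha}\iint K(Z-Z')\partial_xZ'q'=\iint\Big[\partial_2K(Z-Z')\,f\,\partial_xZ'+\nabla^\perp K(Z-Z')(1+\zeta_x')f'\Big]q' ,
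\end{equation}
and likewise for $K^\flat$. Hence $\|W-W^0\|_{I_l}\lesssim G[f]_l$. Together with Lemma~\ref{lem:slow}, this bounds $W\eta_x-W^0\eta_x^0-W_lf_x$ as in \eqref{eq:N}. The change of $V\circ Z$ has norm at most $\delta\|f\|_{I_l}$. It remains to treat the second component of the integral in \eqref{eq:ubar}.

For $K^\flat$ we use \eqref{eq:var}. The first term contains the factors $f$ and $\eta'_x$, so it obeys \eqref{eq:N}. In the second term, for $z'\in I_m$, we replace $Z-Z'$ by $(x-x',z_l-z_m)$ and drop $\zeta_x'$. This produces the sum in \eqref{eq:f}. The intervals have length at most $2h\le\delta\sqrt h$ and are at least $b/2$ apart. So the argument of the kernel has changed by
\[
\tO(\delta+\|f\|+\|f_x\|)\big(|x-x'|+|z_l-z_m|+\sqrt h\big).
\]
By \eqref{eq:K} for $K^\flat$, the error obeys \eqref{eq:N}. Note that $\|f_z\|$ does not enter this bound.

For $K^\sharp$ we do not integrate by parts. The term with $\eta_x^0$ is $\lesssim G\delta[f]_l$. In the term with $f_x'$, the kernel has $L^1$ norm $\lesssim\sqrt h$ in $x'$ if $m=l$, and at most $e^{-cb^2/h}\le h_\se$ if $m\ne l$. Since $q_\se\le h_\se$, this proves \eqref{eq:N}.

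Finally, \eqref{eq:Nz} follows from \eqref{eq:dz}, because the sum in \eqref{eq:f} does not depend on $z\in I_l$. All these bounds hold term by term before the supremum in time is taken, which justifies the remark on weights.
\end{proof}

\subsection{Growth of the wave}
Let $n\ge2$. Before time $t_1$ the wave number $\kappa$ is huge, and the seed wave has almost no effect on the other curves. For $t\le t_1$ and $l\ne\se$, we therefore keep only the harmonic $j=0$ of $f$ and of \eqref{eq:f}. We call this the truncated equation.

\begin{lemma}[\bf The wave up to time $t_2$]\label{lem:grow}
The truncated equation has a solution on $[0,t_2]$ whose initial value is $2e^{-\Gamma}\cos\phi$ on $I_\se$ and zero elsewhere. It satisfies $\|f\|\le\sigma^{B-C}$ and $\|f_z\|_1\le\sigma^{B/2}$. On the main intervals, with $Y$ as in Lemma~\ref{lem:ODE},
\begin{equation}\label{eq:t2}
\big\|f-2|q_l|^{-1/2}\operatorname{Re}(Y_le^{i\phi})\big\|_1\le C\sigma^{3B/2}.
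\end{equation}
The terms dropped from \eqref{eq:curves} by the truncation are $O(e^{-2M})$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:grow}]
Set $Y=0$ and $\rho=\rho(t_1)$ for $t\le t_1$. Use the weight $\tilde\rho=\rho+e^{-\Gamma}$ on $I_\se$, and $\tilde\rho=\rho$ on the other intervals. Since $q_\se(\rho+e^{-\Gamma})\le2\rho$, the weighted version of $[f]_l$ is at most $C\|f/\tilde\rho\|$.

We first simplify the left side of \eqref{eq:f}. On the harmonic $j=0$ we replace it by $(D-\mathcal H)f$. On a harmonic $j\ne0$ we replace each Fourier multiplier by its value at $j\kappa$. The errors are $\lesssim G[\partial_{\rm s}f]_l$. For $j=0$ we saw this in Lemma~\ref{lem:slow}. For $j\ne0$, the error in the nonlocal term is $G$ times the convolution of $\partial_{\rm s}f_j$ with $\int_x^{\pm\infty}\partial_1K^\flat(x',z_l-z_m)e^{-ij\kappa x'}dx'$, where $\pm=\sgn x$. By one integration by parts, this kernel has $L^1$ norm $\lesssim1$.

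The simplified system has a propagator of norm at most $\sigma^{-C}$ for $f/\tilde\rho$. For $j=0$ this follows from Lemma~\ref{lem:mult}(a). For $j\ne0$, the averages of $f_j$ with weight $q$ over the main intervals, multiplied by $|q_l|^{1/2}$, solve \eqref{eq:ODE} with a forcing coming from $I_\se$ and $I_\ey$. So Lemma~\ref{lem:ODE}(a) applies to them. The deviations from these averages only rotate. The values on $I_\se$ and $I_\ey$ are found by integration. Their response feeds back with a factor at most $\delta$, and is absorbed.

Let $f^\lin$ solve the simplified system with the given initial value. Then $\partial_{\rm s}f^\lin=0$ and $\|f^\lin/\tilde\rho\|_1\le\sigma^{-C}$. On the main intervals $f^\lin$ agrees with the wave in \eqref{eq:t2} up to $\sigma^B\rho$. Consider the set
\[
\|(f-f^\lin)/\tilde\rho\|_1\le\sigma^{B/2},\qquad\|f_z\|_1\le\sigma^{B/2}.
\]
For $t\ge t_1$ we have $\kappa\le\sigma^{-5}$ and $\tilde\rho\le2\sigma^B$. For $t\le t_1$ we only have $\kappa\le e^{3T}$. But then $\kappa\partial_\phi$ acts only on $I_\se$, and in \eqref{eq:N}--\eqref{eq:Nz} it comes with an extra factor $h_\se$ or $\tilde\rho$, each at most $e^{-S}$. Hence on this set
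\[
\|\NN(f)/\tilde\rho\|+\|\partial_z\NN(f)\|+G\|\partial_{\rm s}f/\tilde\rho\|+G\|\partial_{\rm s}f_z\|\le\sigma^{B-C}.
\]
Solve the simplified system with $\NN(f)$ and the errors on the right side. By \eqref{eq:CK}, the result lies in the same set. Schauder's theorem gives the solution.

The dropped terms are the harmonics $j\ne0$ of the velocity induced by $I_\se$ on the other curves. Each is an integral in $x'$ containing the factor $e^{ij\kappa(x'-x)}$. The rest of the integrand is holomorphic for $|\operatorname{Im}x'|\le b/100$. Shifting the contour bounds their sum by $e^{CT-b\kappa/100}\le e^{-2M}$, since $\kappa\ge\sigma^{-5}$.
\end{proof}

\subsection{The final phase}
After time $t_2$ the curves in $I_\ey$ roll up, and we stop following them and the seed. Decompose $\vartheta=\vartheta^{\rm m}+\vartheta^{\rm w}+\vartheta^{\rm r}$. Here $\vartheta^{\rm m}$ comes from the three main fronts, $\vartheta^{\rm w}$ from $I_\se\cup I_\ey$, and $\vartheta^{\rm r}$ from the seeds of the later layers. Each part is transported by the true flow, and
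\begin{equation}\label{eq:parts}
|\vartheta^{\rm w}|\le\delta^{10},\qquad|\vartheta^{\rm r}|\le e^{-M/\sigma}.
\end{equation}
We decompose $\bar\vartheta$ in the same way, and write $\bar\vartheta_0$, $\bar u^0$ for the objects built from $Z^0$.

Use $(x,z)$ as coordinates through $X=Z^0(x,z,t)$. Define a cutoff and a field by
\[
\chi=\Theta\Big(2-\frac{40}b\big[\operatorname{dist}(z,\{z_\se,z_\ey\})-G\sigma^{3/2}(t-t_2)\big]\Big),\qquad V^{\rm w}=G\nabla^\perp K*\big[\chi(\vartheta^{\rm w}-\bar\vartheta_0^{\rm w})\big].
\]
On $[t_2,t_3]$, $\chi$ is supported within $b/10$ of $z_\se$ and $z_\ey$. Whatever the behavior of $\vartheta^{\rm w}$, the field $V^{\rm w}$ is bounded by $\delta^5$. It is also holomorphic, with the same bound, within distance $b/100$ of the main curves. On $[t_2,t_3]$ we set $f=0$ on $I_\se\cup I_\ey$, add $V^{\rm w}$ to $\bar u$, and solve \eqref{eq:curves} on the main intervals only.

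\begin{lemma}[\bf The wave up to time $t_3$]\label{lem:final}
This problem has a solution on $[t_2,t_3]$ that continues the previous one on the main intervals. (If $n=1$, it starts from the initial datum.) For $-1-2b\le z\le-1-b/2$,
\begin{equation}\label{eq:wave}
G\nabla^\perp K*(\bar\vartheta^{\rm m}-\bar\vartheta^{\rm m}_0)=2G\,\nabla^\perp_{x,z}\operatorname{Re}\big(Y_{-1}E_\kappa(z+1)e^{i\kappa x}\big)+O(\sigma^{1/4}G|Y|)\quad\mbox{in }C^1.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:final}]
We no longer separate harmonics. We use the norms
\[
\|g\|=\sum_{\nu\ge0}\sup_{[t_2,t_3]}\frac{r^\nu}{\nu!}\|\partial_x^\nu g\|_{L^\infty},\qquad r=T^{-1}e^{-\Sigma(t-t_2)/T},\qquad\|g\|_1=\|g\|+\|g_x\| .
\]
Now \eqref{eq:CK} holds with a constant $\lesssim\Sigma^{-1}$. Lemma~\ref{lem:N} holds as before, and $V^{\rm w}$ adds terms of norm at most $\delta^4$. Let $f^\lin=2|q_l|^{-1/2}\operatorname{Re}(Y_le^{i\kappa x})$. This solves \eqref{eq:f} with $\NN=0$, and $\|f^\lin\|_1\lesssim\sigma^2$. On the set
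\[
\big\|(f-f^\lin)/|Y|\big\|_1\le\sigma^{1/3},\qquad\|f_z\|_1\le\sigma^{1/3},
\]
we have $\|\NN(f)/|Y|\|+\|\partial_z\NN(f)\|\lesssim G\sigma^2$. Solve \eqref{eq:f} with this right side, and recall that $G/\Sigma=\sigma^{-1}$. By Lemmas~\ref{lem:mult}(b) and~\ref{lem:grow}, the two norms of the result are $\lesssim\sigma^{1/2}$ and $\lesssim\sigma$ respectively. Here we used that $|Y|$ is comparable to $\sigma^Be^{\Sigma(t-t_2)}$. So Schauder's theorem applies again.

To obtain \eqref{eq:wave}, use \eqref{eq:var} at a fixed point $X$, where its first term is absent. The fronts $0$ and $1$ contribute only $\tO(\sigma G|Y|)$ to the field of $f^\lin$.
\end{proof}

\section{Comparison with the true solution}\label{sec:compare}

We have no information on the layer outside the window $|X|\le M\ell$. The far part of its influence is contained in $V$, and has been included in the approximate solution exactly. The near part turns out to be exponentially small at the center of the window.

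\begin{lemma}[\bf Local stability]\label{lem:compare}
For $t\le t_3$ we have $\|\vartheta^{\rm m}-\bar\vartheta^{\rm m}\|_{L^1(|X|\le M\ell/100)}\le e^{-M/5}$. On $|X|\le\ell$, the true velocity differs from $(2\gamma X_1+\lambda X_2,0)+\bar u$ by at most $e^{-M/20}$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:compare}]
Let $g_1=\vartheta^{\rm m}-\bar\vartheta^{\rm m}$. Let $g_2=\vartheta^{\rm w}-\bar\vartheta^{\rm w}$ for $t\le t_2$, and $g_2=(1-\chi)(\vartheta^{\rm w}-\bar\vartheta_0^{\rm w})$ afterwards. Put $g=|g_1|+|g_2|$. In the window, $g$ vanishes initially, and it does not increase at the switch at time $t_2$. By \eqref{eq:frame} and \eqref{eq:parts}, the difference of the two velocities in the window is
\[
\tilde u=G\nabla^\perp K*(g_1+g_2)+O(e^{-2M}).
\]

By (i) and (iii), the particles in $\{|X|\le M\ell,\ \pm X_2\ge\ell\}$ started in $\mathcal S_n$, outside the strip that contains the fronts. By continuity in time, they started on the corresponding side of that strip. Since $|\eta^0|\le\delta\ell$, it follows that $g=0$ on these two sets.

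Along the true flow, the derivative of $g$ is at most $(|\tilde u|+Ce^{-2M})\,\mathfrak m$, where
\[
\mathfrak m=|\nabla\bar\vartheta^{\rm m}|+|\nabla\bar\vartheta^{\rm w}|+|\nabla\chi|,
\]
and the last term is present only for $t\ge t_2$. For those times we used two facts. First, $\bar\vartheta_0^{\rm w}$ is locally constant where $\chi\neq1$. Second, $\chi$ is non-decreasing along the approximate flow, because $|\dot z|\lesssim G\sigma^2$ on its support, by \eqref{eq:wave}.

Let $\psi=\exp(-|X_1|/\tilde\ell)$ with $\tilde\ell=\ell\exp(-2\int_0^t\gamma_-)$. Where $g\ne0$ in the window, we have $|\dot X_1-2\gamma X_1|\le3S^3\ell$ by \eqref{eq:weak}. Also $\dot\ell/\ell\le\max\{\gamma,0\}$. Hence the derivative of $\psi$ along the flow is at most $CS^3\psi$. The density $\mathfrak m$ is carried by Lipschitz graphs, with bounded mass per unit length. So \eqref{eq:K} gives
\[
\int|\nabla K(X-X')|\,\mathfrak m(X)\psi(X)\,dX\lesssim\psi(X').
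\]
Therefore $\mathcal I=\int_{|X_2|\le2\ell}g\,(\psi-e^{-M/2})_+dX$ satisfies
\[
\dot{\mathcal I}\lesssim G\,\mathcal I+e^{CT-M/2}.
\]
The last term accounts for the region where $\psi\le e^{-M/2}$, and for the Gaussian tail of $K$ coming from outside the window. Since $S^CG\le\sigma M$, Gr\"onwall's inequality gives $\mathcal I\le e^{-M/3}$. This proves the first claim, for $g$ as well as for $g_1$. The second follows from H\"older's inequality, since $g$ is bounded and $\|\nabla K\|_{L^{3/2}}\le e^{CT}$.
\end{proof}

We record the consequences near the next layer. Let
\[
\mathcal O=\{|z-z_\ey|\le b/10,\ |X_1|\le\ell/40\}.
\]
Trace backward in time a particle from the set defined with twice these dimensions. By \eqref{eq:weak} it stays in $|X|\le\ell$, because $\dot X_1=2\gamma X_1+O(S^3\delta\ell)$ while $|z|\le2$. Up to time $t_2$ we have $|\bar u-\bar u^0|\lesssim G\|f\|$, so its coordinate $z$ changes by at most $\sigma^{B/2}$. After $t_2$ it changes by $\tO(\sigma)$, by \eqref{eq:wave}. Hence all these particles started in $\mathcal S_{n+1}$, and layer $n$ is constant on them.

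In particular, $g_1$ vanishes within distance $b/20$ of $\mathcal O$, so the field it generates is negligible in $C^1(\mathcal O)$. In the moving frame, the gradient of $v_+$ on $\mathcal O$ is therefore
\begin{equation}\label{eq:gradv}
\begin{pmatrix}2\gamma&\lambda+GU'(z)\\0&0\end{pmatrix}+\tO(G\delta)+
\begin{cases}O(\sigma^{B/2}),&t\le t_2,\\ \mbox{the gradient of \eqref{eq:wave}},&t\ge t_2.\end{cases}
\end{equation}

\section{The cat's eye}\label{sec:eye}

We call a particle \emph{marked} if it started in the strip $|x_2-y_{n+1}|\le2w_+(0)$. Consider marked particles that stay in $\mathcal O$ for $t\in[t_2,t_3]$. With the coefficients in the last two formulas frozen at $t_2$, define
\begin{gather*}
\varsigma=\widetilde\Sigma(t-t_2),\qquad\varphi=\kappa x-\Omega(t-t_2)+\arg Y_{-1}(t_2)+\pi,\\
\omega=\widetilde\Sigma^{-1}\Big[\kappa G\big(U(z_\ey)-U(z_\se)+U'(z_\ey)(z-z_\ey)\big)-\Omega\Big],\\
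\EE=2\kappa^2G^2\widetilde\Sigma^{-2}\,U'(z_\ey)E_\kappa(z_\ey+1)\,\sigma^Be^\varsigma .
\end{gather*}
The quantity $\EE$ is comparable to $k_c|Y|/\sigma^2$, so it reaches $S^2$ before time $t_3$. We stop at that moment. By Lemmas~\ref{lem:ODE}(c), \ref{lem:slow}, \ref{lem:final} and~\ref{lem:compare}, these particles obey the equations of a pendulum in growing gravity:
\begin{equation}\label{eq:pend}
\frac{d\varphi}{d\varsigma}=\omega+O(S^{-70}),\qquad\frac{d\omega}{d\varsigma}=\EE\sin\varphi+O(S^{-70}),\qquad|\omega(0)|\le C\eps .
\end{equation}
The energy $H=\omega^2/2-\EE(1-\cos\varphi)$ satisfies
\begin{equation}\label{eq:H}
H(0)\le C\eps^2,\qquad\frac{dH}{d\varsigma}=-\EE(1-\cos\varphi)+O(S^{-60}).
\end{equation}

\begin{lemma}[\bf No return]\label{lem:return}
If $H(\varsigma_1)\ge-2\eps^2$, then $\varphi$ varies by at most $1/10$ on $[0,\varsigma_1]$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:return}]
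By \eqref{eq:H}, $\int_0^{\varsigma_1}\EE(1-\cos\varphi)\,d\varsigma\le C\eps^2$. While $\EE\le1$, the Cauchy--Schwarz inequality gives $|\omega|\le C\eps$, so $\varphi$ varies by at most $C\eps\Lg$. When $\EE\ge1$ we have $|d\varphi/d\varsigma|\le C\EE$. So the strictly increasing function $\varphi-\sin\varphi$ varies by at most $C\eps^2$ during that period.
\end{proof}

\begin{lemma}[\bf Stretching]\label{lem:stretch}
Let $\mathbf M(t)$ be the average of $\nabla v_+$ over a moving segment in $\mathcal O$, possibly a point. Assume that $|\varphi|\le1$ and $|z-z_\ey|\lesssim\sigma$ on the segment for $t\ge t_2$. Let $\dot{\bar\xi}=\mathbf M\bar\xi$ with $\bar\xi(0)=\xi(0)$, and let $\bar\gamma=\frac d{dt}\ln|\bar\xi|$. Then $\bar\gamma\ge\gamma-\sigma^2$ throughout, and $|\bar\xi|=(1+o(1))|\xi|$ for $t\le t_2$. For $t\ge t_2$,
\begin{equation}\label{eq:ric}
\begin{aligned}
\bar\gamma&=\gamma+\widetilde\Sigma\Big[\big(1+O(S^{-70})\big)\mathsf r+O\big(\sigma^{1/2}\min\{\EE,1\}\big)\Big],\\
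\frac{d\mathsf r}{d\varsigma}&=\EE\big(\overline{\cos\varphi}+O(S^{-70})\big)-\big(1+O(S^{-70})\big)\mathsf r^2+O(\sigma^{1/2})\,\mathsf r,
\end{aligned}
\end{equation}
where $|\mathsf r(0)|\le\sigma^{B/2-C}$, and $\overline{\cos\varphi}$ is the average over the segment.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:stretch}]
In the moving frame $\bar\xi$ is initially horizontal. By \eqref{eq:gradv} and $\int\gamma_-\le1$, its slope is $O(\sigma^{B/2})$ up to time $t_2$. So $\bar\gamma=\gamma+O(\sigma^{B/2-C})$ on that interval. For $t\ge t_2$, let $\mathsf r$ be the slope multiplied by $GU'(z_\ey)|_{t=t_2}/\widetilde\Sigma$. Then \eqref{eq:ric} is the Riccati equation of the matrix \eqref{eq:gradv}. Since $\cos1>1/2$, comparison gives $\mathsf r\ge c\min\{\EE,1\}-\sigma^{B/3}$. The lower bound on $\bar\gamma$ follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
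\emph{Choice of the trajectory.} At time $t_2$, the top and the bottom of $\mathcal O\cap\{|X_1|\le10\}$ consist of particles from opposite sides of the line $x_2=y_{n+1}$. So the image of this line crosses the set from left to right. After shifting $\varphi$ by a multiple of $2\pi$, we find an arc of this image on which $\varphi$ runs from $-1$ to $1$. Its particles are marked, and they stay in $\mathcal O$ on $[0,t_3]$.

The particles of the arc that ever have $\varphi>1/2$ form a non-empty open subset of it. So do those that ever have $\varphi<-1/2$. These two subsets are disjoint by Lemma~\ref{lem:return}, because $H\ge0$ when $\varphi=0$. Hence some particle $\bc_+$ of the arc has $|\varphi|\le1/2$ until $\EE=S^2$.

In the range $|\varphi|\le1/2$, the system \eqref{eq:pend} is hyperbolic, with rates comparable to $\pm\sqrt\EE$. We estimate $\sqrt\EE\varphi-\omega$ forward in time and $\sqrt\EE\varphi+\omega$ backward in time, and find that along $\bc_+$
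\begin{equation}\label{eq:saddle}
|\varphi|\le S^{-10}\qquad\mbox{for }\sqrt S\le\sqrt\EE\le0.9S .
\end{equation}
By \eqref{eq:H}, it follows that $H\ge-\eps^2$ along $\bc_+$ as long as $\sqrt\EE\le0.9S$.

\emph{Property (ii).} Apply Lemma~\ref{lem:stretch} to the point $\bc_+$, so that $\bar\xi=\xi_+$. The integral of the negative part of the new stretching rate is at most $1-1/S+\sigma^2\le1-1/S_+$. By \eqref{eq:ric} and \eqref{eq:saddle}, we have $\mathsf r=\sqrt\EE+O(1)$ for $2\sqrt S\le\sqrt\EE\le0.9S$, and $\mathsf r\le2\sqrt\EE+1$ before that. Since $T\le\sqrt S$,
\[
\ln|\xi_+|=2\sqrt\EE+O(\sqrt S)\qquad\mbox{for }t\ge t_2 .
\]
Recall that $T_+=S$. Thus $\ln|\xi_+|$ does reach $T_++1$, and this defines the new final time. Whenever $\ln|\xi_+|\in[T_+-\sqrt{T_+},T_++1]$, we have $\sqrt\EE=S/2+O(\sqrt S)$. The new stretching rate is then
\[
\tfrac12\Sigma S\big(1+O(\eps^2+S^{-1/2})\big).
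\]
By \eqref{eq:Gamma}, $\frac12\Sigma S$ is the value of $\gamma_*$ at stage $n+1$. The relative error is smaller than $\eps_+=A^{-10}\eps$.

\emph{Property (i).} By Lemma~\ref{lem:stretch}, $R_+$ is comparable to $1/|\xi|=w/\delta^3$ at all these times. Since $A\gg B$, the ball $B(\bc_+,\sigma_+R_+)$ has radius less than $\sigma$ in the coordinates $X$. So it lies in $\mathcal O$, and its particles started in $\mathcal S_{n+1}$. Layer $n$ is constant within distance $bw/10$ of $\bc_+$. Hence its velocity is holomorphic on the complex ball, with gradient at most $C\mu\,p(b^2w^2)T\lesssim G$. Adding the bound $S^3$ for $\nabla v$ gives $|\nabla v_+|\le\sigma^{-3}=S_+^3$.

\emph{Property (iii).} Let $\bx(\cdot)$ be a marked particle, and put $\mathbf d=\bx-\bc_+$. Suppose that $|\mathbf d(t)|\le M_+\delta_+^2R_+(t)$ at some time $t$. We must show that the component of $\mathbf d(t)$ normal to $\xi_+$ is less than $\delta_+^2R_+(t)$.

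At time $t$ the two particles are within $\sigma^{10}$ of each other in the coordinates $X$. If $t\ge t_2$, then $\bx$ has energy at least $-2\eps^2$ at time $t$. By Lemma~\ref{lem:return} it has $|\varphi|\le0.7$ on $[t_2,t]$. Before $t_2$, the labels $x$ of the two particles differ by $\tO(G)$. So the segment between them satisfies the assumptions of Lemma~\ref{lem:stretch} on $[0,t]$, and $|\mathbf d|\le R_+$ there. By \eqref{eq:weak} at stage $n+1$,
\[
\dot{\mathbf d}=\mathbf M\mathbf d+O(\delta_+^5R_+).
\]

Let $d_\parallel$ and $d_\perp$ be the components of $\mathbf d$ along and across $\bar\xi$. Since $\mathbf M$ has trace zero,
\[
\frac d{dt}\big(|\bar\xi|d_\perp\big)=O\big(\delta_+^5|\bar\xi|R_+\big),\qquad|\bar\xi(0)||d_\perp(0)|\le2\delta_+^3 .
\]
The length $|\bar\xi|$ is non-decreasing up to a bounded factor, and $R_+$ is comparable to $1/|\bar\xi|+e^{-T}$. Hence $|d_\perp|\le C\delta_+^3R_+$ on $[0,t]$. Next,
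\[
\dot d_\parallel=\bar\gamma d_\parallel+O(S_+^3\delta_+^3R_+).
\]
Integrating this backward from $t$ gives $|\mathbf d|\le CM_+\delta_+^2R_+$ on all of $[0,t]$.

By property (i) and Cauchy's estimate, we can now replace $\mathbf M$ by $\nabla v_+(\bc_+)$:
\[
\dot{\mathbf d}=\nabla v_+(\bc_+)\,\mathbf d+O(\sigma_+^{-10}\delta_+^4R_+).
\]
We repeat the estimate for $d_\perp$ with $\xi_+$ in place of $\bar\xi$. It shows that the component of $\mathbf d(t)$ normal to $\xi_+$ is at most $C\delta_+^3R_+(t)<\delta_+^2R_+(t)$. This proves (iii), and completes the proof of the proposition.
\end{proof}

\end{document}
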